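\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent\textit{Proof: }}
\newcommand{\fin}{\hfill////\medskip}

\begin{document}

\title{The asymptotic distribution of the secular coefficients of circular ensembles in the frozen phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit law of the coefficients of the characteristic polynomial of the circular $\beta$-ensemble, and of the holomorphic multiplicative chaos, for every $\beta<2$. It is a stable law of index $\sqrt{2\beta}$ with a random scale given by the critical chaos. The proof runs solutions of backward equations along the Szeg\H{o} recursion, so that only cross terms have to be estimated. It also gives, for every $\beta>0$, the frozen law of the partition function that Fyodorov and Keating predicted for Haar unitary matrices.
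\end{abstract}

\section{Introduction}

The circular $\beta$-ensemble is the law of $N$ angles with density proportional to $\prod_{j<k}|e^{i\vartheta_j}-e^{i\vartheta_k}|^\beta$. Its secular coefficients are defined by
$$
\chi_N(z)=\prod_{j=1}^N(1-ze^{-i\vartheta_j})=\sum_{n=0}^Nc^{(N)}_nz^n .
$$
For fixed $n$ they converge in law to the Taylor coefficients $c^{(\infty)}_n$ of the holomorphic multiplicative chaos $\exp(\sqrt{2/\beta}\sum_{k\ge1}\mathcal N_kz^k/\sqrt k)$, where the $\mathcal N_k$ are independent standard complex Gaussian variables. One would like to know their size and their limit law when $n$ also tends to infinity.

Diaconis and Gamburd~\cite{DG} raised this problem for $\beta=2$. Najnudel, Paquette and Simm~\cite{NPS} found the order of magnitude for $\beta\ge2$. For $\beta>4$ and $n=o(N)$ they proved that the limit is mixed normal, the variance being the mass of a Gaussian multiplicative chaos. The limit theorem was extended to $\beta>2$ in their work with Vu~\cite{NPSV}, and to $\beta=2$, in a slightly smaller range of $n$, by Atherfold and Najnudel~\cite{AN}.

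For $\beta<2$ the integral of $|\chi_N|^2$ is carried by a few peaks. This is the frozen phase, and to our knowledge no limit law was known in it, even for $N=\infty$. For finite $N$ and $1<\beta<2$, the paper~\cite{NPS} gives an upper bound up to a power of $\log n$ when $N$ exceeds a power of $n$. Its authors expect neither restriction to be sharp.

Two lines of work suggest what should happen. The first concerns the peaks. Chhaibi, Madaule and Najnudel~\cite{CMN} proved that the centred maximum of $\log|\chi_N|$ is tight. Paquette and Zeitouni~\cite{PZ} proved its convergence and a Poisson approximation of the extremal landscape. Lambert, Najnudel, Paquette and Zeitouni~\cite{LNPZ} identified the law of the total intensity. The second concerns sums over the peaks. Fyodorov and Keating~\cite{FK}, following Fyodorov and Bouchaud~\cite{FB}, predicted the limit law of $\int|\chi_N|^\gamma$ for $\beta=2$ and $\gamma>2$, and its exponent of growth was confirmed in~\cite{ABB}. Mixed stable limits are known for supercritical Gaussian chaos~\cite{MRV1}, for complex branching Brownian motion~\cite{MRV2,HK}, and for the Fourier coefficients of the critical chaos measure~\cite{CCFG}.

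Here we obtain the exact order and the limit law of $c_n^{(N)}$ for all $\beta<2$, including indices proportional to $N$. We adapt a device that Al\`os and Fukasawa~\cite{AF} used for the discretization error of It\^o integrals. They evaluate a solution of the heat equation at the variance still to come and at the current value of the process. The second order term of It\^o's formula then cancels, and for a martingale the whole error is a cross term. In the frozen phase a few peaks drive both the coefficient and its variance, so one cannot expect this term to be small. We therefore use the device locally. Each short arc of the circle receives its own solution of a backward equation, which over most scales is the heat equation with an absorbing barrier. Running the product of these solutions along the Szeg\H{o} recursion leaves cross terms between different arcs, and these are small. Our solutions are adapted, so the anticipating calculus of~\cite{AF} is not needed. The use of barriers, and of a Cauchy argument for the limiting constant, follows Bramson, Ding and Zeitouni~\cite{BDZ}. Gaussian block approximations of the recursion appear in~\cite{CMN,PZ}.

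\section{The Szeg\H{o} recursion and the critical chaos}

This section fixes the model and lists the results that we quote. Put
$$
\theta=2/\beta,\qquad \alpha=2/\sqrt\theta=\sqrt{2\beta},\qquad w_n=n^{\sqrt\theta-1}(\log n)^{-\frac34\sqrt\theta}.
$$
On the unit circle $\T$, the symbols $\dd z$, $|J|$, $\|f\|_s$, $\langle f,g\rangle=\int f\bar g$ and $\hat f(k)$ refer to normalized Lebesgue measure. Lengths and distances are in radians. The letters $C,c$ denote positive constants that may change from line to line.

Let $\zeta_1,\zeta_2,\dots$ be independent standard complex Gaussian variables, let $\eta$ be independent of them and uniform on $\T$, and set
$$
\xi_k=\frac{\zeta_k}{|\zeta_k|}\big(1-e^{-\theta|\zeta_k|^2/k}\big)^{1/2}.
$$
Then $\xi_k$ is rotation invariant, $|\xi_k|^2$ has the law $\mathrm{Beta}(1,k/\theta)$, $E|\xi_k|^2\le\theta/k$, and $E|\xi_k-\sqrt{\theta/k}\,\zeta_k|^2\le Ck^{-3}$. Write $\mathcal F_b=\sigma(\xi_k:k\le b)$ and $E_b=E[\,\cdot\,|\mathcal F_b]$.

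Let $\mathsf C$ be complex conjugation. For real $0\le b\le b'$ and $z\in\T$, define
$$
T_{b,b'}(z)=\prod_{b<k\le b'}(I+\xi_kz^k\mathsf C),\qquad P_b(z)=T_{0,b}(z)1=\sum_{0\le j\le b}a_{b,j}z^j .
$$
The product is a real-linear map of $\mathbb C$, with later factors on the left. Thus
\begin{equation}\label{rec}
a_{k,j}=a_{k-1,j}+\xi_k\overline{a_{k-1,k-j}} .
\end{equation}
By Killip and Nenciu~\cite{KN} (see also~\cite{CMN}) and by~\cite[Proposition 3.1]{CN}, we may and do take
$$
\chi_N=(I+\eta z^N\mathsf C)P_{N-1},\quad c_n^{(N)}=a_{N-1,n}+\eta\,\overline{a_{N-1,N-n}},\quad c_n^{(\infty)}=\lim_{k\to\infty}a_{k,n}.
$$

\begin{thm}\label{known}
Let $\beta>0$.

(a) \cite{CMN} The variables $\log(\|\chi_N\|_\infty/(Nw_N))$, $N\ge2$, are tight.

(b) \cite{PZ} As $m\to\infty$ through powers of $2$, the measures
$$
D_m(\dd z)=m^{-1}|P_m(z)|^\alpha\log_+\big(m^2|P_m(z)|^{-\alpha}\big)\,\dd z
$$
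converge weakly, in probability, to a finite random measure $D$.

(c) \cite{LNPZ} The variable $1/D(\T)$ has an exponential law.
\end{thm}

The law of $T_{b,b'}(\cdot)$ is invariant under rotations of $\T$. For fixed $z$ and $p$, the process $(T_{b,b'}(z)p)_{b'\ge b}$ has the law of $(p\prod_{b<k\le b'}(1+\xi_k))_{b'\ge b}$. Moreover,
$$
E|1+\xi_k|^s=\sum_{j\ge0}\binom{s/2}{j}^2E|\xi_k|^{2j}=1+\frac{s^2\theta}{4k}+O(k^{-2})
$$
locally uniformly in $\re s>0$. Hence, for $1\le b\le b'$,
\begin{equation}\label{mom}
E|T_{b,b'}(z)p|^s=(1+O(1/b))\,(b'/b)^{s^2\theta/4}|p|^s .
\end{equation}
For real $s$ the first factor is also bounded away from zero. For $s=\alpha$ the exponent of $b'/b$ equals $1$.

Let $P$ be a polynomial of degree at most $b$, with $b\ge1$. Bernstein's inequality $\|P'\|_s\le b\|P\|_s$ holds for all $0<s\le\infty$ by~\cite{Ar}. It shows that $|P|\ge\frac12\|P\|_\infty$ on an arc of length $1/b$. Together with Taylor's series it gives
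\begin{equation}\label{bern}
\|P(e^{ix}\cdot)-P\|_\alpha\le Cb|x|\,\|P\|_\alpha\qquad\text{if }b|x|\le1 .
\end{equation}

\section{The statement of the main results}

For uniformly bounded random variables, write $Z_n\rightharpoonup Z$ if $E[BZ_n]\to E[BZ]$ for every bounded random variable $B$. The limits below therefore express stable convergence in law.

\begin{thm}\label{main}
Let $0<\beta<2$.

(a) The families $c_n^{(N)}/w_n$ and $w_n/c_n^{(N)}$, for $n\ge2$ and $2n\le N\le\infty$, are tight.

(b) For each $x\in[0,1/2)$ there is $\kappa(x)\in(0,\infty)$ such that, if $n\to\infty$ and $n/N\to x$, with $N=\infty$ allowed,
$$
\exp\big(i\re(\bar t\,c^{(N)}_n)/w_n\big)\rightharpoonup\exp\big(-\kappa(x)|t|^\alpha D(\T)\big),\qquad t\in\mathbb C .
$$

(c) There is $\kappa_*\in(0,\infty)$ such that, for each fixed integer $d\ge0$, as $n\to\infty$,
$$
\exp\big(i\re(\bar t\,c^{(2n+d)}_n)/w_n\big)\rightharpoonup\exp\Big(-\kappa_*\int_\T|t+\bar t\eta z^d|^\alpha D(\dd z)\Big),\qquad t\in\mathbb C .
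$$
\end{thm}

\begin{thm}\label{freeze}
Let $\beta>0$ and $\gamma>\alpha$, and set $\mathcal Z_N=N(Nw_N)^{-\gamma}\int_\T|\chi_N|^\gamma\dd z$. There is $\hat\kappa\in(0,\infty)$ such that, as $N\to\infty$,
$$
\exp(-t^\gamma\mathcal Z_N)\rightharpoonup\exp\big(-\hat\kappa\,t^\alpha D(\T)\big),\qquad t>0 .
$$
\end{thm}

By Theorem~\ref{known}(c), the limiting characteristic function in Theorem~\ref{main}(b) is
$$
2\sqrt s\,K_1(2\sqrt s),\qquad s=\mathrm{const}\cdot|t|^{\sqrt{2\beta}},
$$
where $K_1$ is the modified Bessel function. The expectation in Theorem~\ref{freeze} has a limit of the same form, which for $\beta=2$ is the prediction of~\cite{FK}. Taking $\gamma=2$, we see that $c_n^{(N)}/w_n$ converges in law to a multiple of $\sqrt{\mathcal Z}\,\mathcal N$. Here $\mathcal Z$ is the limit of $\mathcal Z_N$ and $\mathcal N$ is an independent standard complex Gaussian variable. So the mixed normal form of the limit survives the freezing transition.

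\begin{Rem}
Since $c^{(N)}_{N-n}=\eta\overline{c_n^{(N)}}$, it suffices to consider $n\le N/2$. Part (c) contains the middle coefficient for both parities of $N$. When $N-2n\to\infty$ and $n/N\to1/2$ we prove only (a). We do not compute the constants in closed form.
\end{Rem}

\section{The outline of the proof}

We treat both theorems together. Fix $L\ge6$. Let $\sigma\in\T\cup\{0\}$ and
$$
\mathbf a=(r,\rho,|\sigma|)\in[3/2,L]\times[1+1/L,L]\times\{0,1\}.
$$
Let $\varphi:\T\to\mathbb C$ have supremum norm and Lipschitz constant at most $L$. For a large integer $R$, put $\Lambda=e^{(\log R)^2}$ and $h=(\log R)^3$. We consider two cases.

\begin{description}
\item[(A)] Here $\theta>1$, $\gamma=2$, $g(e^{ix})=\varphi(e^{ix})(e^{inx}+\sigma e^{i\rho nx})$ for $0\le x<2\pi$, and
$$
X=w_n^{-1}\re\langle P_{rn/2}-P_{n/2},g\rangle .
$$
\item[(B)] Here $\gamma>\alpha$, $\rho=2$, $|\sigma|=1$, $\varphi$ is a constant in $[1/\Lambda,L]$, and
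$$
X=i\,n\,\varphi^\gamma(nw_n)^{-\gamma}\int_\T|(I+\sigma z^n\mathsf C)P_{rn/2}|^\gamma\dd z .
$$
\end{description}
In both cases $\gamma>\alpha$ and $|e^{iX}|\le1$. Constants may depend on $\beta,\gamma,L$ only. We write $\varepsilon_R$ for any quantity that is uniformly $O(R^{-p})$ for every $p$. Examples are $R^C\Lambda^{-c}$ and $\Lambda^Ce^{-h}$. Set
$$
\ell=\lfloor\log_2(n/2)\rfloor,\qquad j_0=\lfloor\ell^{1/4}\rfloor,\qquad m=2^{j_0}.
$$

\begin{proposition}\label{key}
In each case there are continuous functions $\kappa_R(\mathbf a)$, independent of $n$, $\varphi$, $\arg\sigma$ and $L$, with the following property. For all large $R$ we have $0\le\kappa_R\le R^C$ and, if $R^4\le\ell\le R^5$,
$$
E\Big|E_m[e^{iX}]-\exp\Big(-\kappa_R(\mathbf a)\int|\varphi|^\alpha\dd D_m\Big)\Big|\le CR^{-c}\big(1+\kappa_R(\mathbf a)\|\varphi\|_\infty^\alpha\big).
$$
\end{proposition}

The proposition is the sum of three estimates. Lemma~\ref{reduce} replaces $X$ by a sum $\sum_JX_J$ over short arcs. Section~\ref{leading} constructs a product $U_j$ of backward solutions with terminal value $U_{\ell+1}=\prod_Je^{iX_J}$, and Lemma~\ref{cross} shows that
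$$
E\big|E_m[U_{\ell+1}]-U_{j_0}\big|\le\varepsilon_R .
$$
Lemma~\ref{lead} identifies $U_{j_0}$ with the exponential above. We now deduce the theorems, using also Lemmas~\ref{var} and~\ref{anti}.

\medskip\noindent Step 1). We show that $\kappa_R$ converges uniformly to a finite continuous function $\kappa_\infty$. Given $R\le R'\le2R$, choose $n$ with $\ell=16R^4$, and let $\varphi$ be the positive constant with $\varphi^\alpha=(1+\kappa_R+\kappa_{R'})^{-1}$. For large $R$, Proposition~\ref{key} applies to the same $X$ with both $R$ and $R'$. Hence
$$
\big|Ee^{-\kappa_R\varphi^\alpha D_m(\T)}-Ee^{-\kappa_{R'}\varphi^\alpha D_m(\T)}\big|\le CR^{-c}.
$$
On $[0,1]$, the derivative of $s\mapsto Ee^{-sD_m(\T)}$ has modulus at least $E[D_m(\T)e^{-D_m(\T)}]$. This has a positive limit by Theorem~\ref{known}. So $|\kappa_R-\kappa_{R'}|\le CR^{-c}(1+\kappa_R+\kappa_{R'})$, which gives
$$
|\log(1+\kappa_R)-\log(1+\kappa_{R'})|\le CR^{-c}.
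$$
These bounds are summable over dyadic $R$, and the claim follows.

Now take $R=j_0$ and keep $\varphi$ fixed. If $n\to\infty$ and the parameters converge to $\mathbf a$, then $E_m[e^{iX}]$ converges in $L^1$. Since $m\to\infty$, we get
\begin{equation}\label{lim}
e^{iX}\rightharpoonup\exp\Big(-\kappa_\infty(\mathbf a)\int|\varphi|^\alpha\dd D\Big).
\end{equation}
By conditioning on $\eta$, we may let $\sigma$ and $\varphi$ depend on it.

\medskip\noindent Step 2). Let $\theta>1$ and $s_n=\|P_{n/2}\|_2/\sqrt n$. By (\ref{lim}) with $r=6$, $\sigma=0$ and constant $\varphi$, the sequence $a_{3n,n}/w_n$ is tight. Lemma~\ref{anti} shows that $s_n/w_n$ is tight. Also
$$
\|P_k\|_2\ge(k+1)^{-1/2}\|P_k\|_\infty\ge\tfrac12(k+1)^{-1/2}\|\chi_{k+1}\|_\infty ,
$$
so $w_n/s_n$ is tight by Theorem~\ref{known}(a). A second use of Lemma~\ref{anti} proves Theorem~\ref{main}(a).

\medskip\noindent Step 3). For $2n\le N<\infty$,
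$$
\re(\bar t\,c_n^{(N)})=\re\langle P_{N-1}-P_{n/2},\,tz^n+\bar t\eta z^{N-n}\rangle .
$$
Take $r=2(N-1)/n$ and $t\ne0$. For Theorem~\ref{main}(b) with $x>0$, apply (\ref{lim}) with $\varphi=t$, $\sigma=\eta\bar t/t$ and $\rho=(N-n)/n$. For (c), apply it with $\sigma=0$ and $\varphi=t+\bar t\eta z^d$. The constants are positive by (a).

Let $x=0$. Lemma~\ref{var}(b) and Step 2 give
$$
\lim_{k\to\infty}\limsup_{n\to\infty}E\big[1\wedge(|c_n^{(N)}-a_{kn,n}|/w_n)\big]=0 .
$$
By (\ref{lim}) for $a_{kn,n}$, the sequence $E\exp(-\kappa_\infty(2k,2,0)D(\T))$ is therefore Cauchy. Hence $\kappa_\infty(2k,2,0)$ has a limit $\kappa(0)\in[0,\infty]$, and (b) holds with this limit. Part (a) excludes the values $0$ and $\infty$.

\medskip\noindent Step 4). Theorem~\ref{freeze} is (\ref{lim}) in case (B), with $n=N$, $r=2-2/N$, $\sigma=\eta$ and $\varphi=t$. Bernstein's inequality gives $\mathcal Z_N\ge c(\|\chi_N\|_\infty/(Nw_N))^\gamma$, so $\hat\kappa>0$ by Theorem~\ref{known}(a).

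\section{The approximating processes}

We first compare a coefficient with its conditional variance. We then replace the recursion by one with finite range of dependence, and cut the circle into arcs.

\subsection{The remaining variance of a coefficient}

\begin{lem}\label{var}
(a) For $1\le b\le b'\le Lb$ and deterministic $f\in L^2(\T)$, $g\in L^\infty(\T)$,
$$
E|\langle(T_{b,b'}-I)f,g\rangle|^2\le Cb^{-1}\|f\|_2^2\|g\|_\infty^2 .
$$
(b) For $n\ge2$ and $3n\le K<N\le\infty$, we have $E_{n/2}|c_n^{(N)}-a_{K,n}|^2\le Cs_n^2\,n/K$.
\end{lem}
\pf (a) The process $f_k=T_{b,k}f$ is a martingale, and
$$
\langle f_{b'}-f,g\rangle=\sum_{b<k\le b'}\xi_k\overline{\widehat{f_{k-1}g}(k)} .
$$
By orthogonality and Jensen's inequality, the second moment is at most $(\theta/b)\sum_kE|\widehat{f_{b'}g}(k)|^2$. Bessel's inequality and (\ref{mom}) give the claim.

(b) Put $x_l=\sum_{j\le n}E_{n/2}|a_{l,j}|^2$. Let $l\ge3n$ and $0\le j\le n$. By (\ref{rec}), $a_{l,l-j}=\sum_{k=l-j}^l\xi_k\overline{a_{k-1,k-l+j}}$. Orthogonality and Jensen's inequality give
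$$
E_{n/2}|a_{l,l-j}|^2\le2\theta x_l/l .
$$
Using (\ref{rec}) again, $x_{l+1}\le(1+2\theta^2n/l^2)x_l$. Hence $x_l\le Cx_{3n}\le Cns_n^2$. The claim follows from the orthogonal decomposition
$$
c_n^{(N)}-a_{K,n}=\sum_{K<l<N}\xi_l\overline{a_{l-1,l-n}}+\eta\,\overline{a_{N-1,N-n}},
$$
whose last term is absent if $N=\infty$. \fin

\begin{lem}\label{anti}
Let $Z$ range over $a_{3n,n}$ and $c_n^{(N)}$, with $n\ge2$ and $2n\le N\le\infty$. Then the variables $Z/s_n$ and $s_n/Z$ are tight.
\end{lem}
\pf Our bounds will be uniform in $N$, so we may assume $N<\infty$. Condition on $\mathcal F_{n/2}$ and divide all coefficients by $s_n$. Lemma~\ref{var} gives $E|Z|^2\le C$, which is the first claim.

Put $k=\lfloor n/2\rfloor$, $a_l=a_{l,n}$ and $u_l=a_{l-1,l-n}$. Then $a_{n-1}=0$ and $a_l=a_{l-1}+\xi_l\bar u_l$. Let $V=n^{-1}\sum_{l=n}^{n+k}|u_l|^2$. By Jensen's inequality, $EV\le n^{-1}E\|P_{2n}\|_2^2\le C$.

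Suppose that each increment of a complex vector process is a predictable vector times an independent rotation invariant scalar. Then the logarithm of its norm is a submartingale, by subharmonicity. Apply this to
$$
j\mapsto n^{-1/2}\big(a_{j\wedge(l-1),\,l-n}\big)_{n\le l\le n+k},\qquad j\ge k .
$$
Its squared norm starts at $1$ and ends at $V$. So $E\log V\ge0$, and $\mathbb P(V<\sqrt\delta)\le C/\log(1/\delta)$ for small $\delta>0$.

Let $S$ be the first $l$ with $|a_l|>\delta$. The function $\phi(a)=|a|^2\wedge4\delta^2$ satisfies
$$
\tfrac12(\phi(a+p)+\phi(a-p))-\phi(a)\ge|p|^2\wedge\delta^2\qquad\text{if }|a|\le\delta .
$$
For $n\le l\le n+k$, the variable $\xi_l$ is symmetric and $\mathbb P(n|\xi_l|^2\ge1/2)\ge c$. Summing the increments of $\phi(a_l)$ therefore gives
$$
E\sum_{l=n}^{S\wedge(n+k)}\big(|u_l|^2/n\big)\wedge\delta^2\le C\delta^2 .
$$
Hence the event that $S>n+k$, $V\ge\sqrt\delta$ and $\max_{l\le n+k}|u_l|^2\le n\delta$ has probability at most $C\sqrt\delta$. If instead $l\le n+k$ is the first index with $|u_l|^2>n\delta$, then $S>l$ forces $n|\xi_l|^2\le4\delta$. This has conditional probability at most $C\delta$. Altogether, $\mathbb P(S>n+k)\le C/\log(1/\delta)$.

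The submartingale property, applied to $a_l$ from time $S$ to the final value $Z$, gives $E[\log(|Z|/\delta);S\le n+k]\ge0$. Since $E|Z|^2\le C$,
$$
\mathbb P\big(S\le n+k,\ |Z|<\delta e^{-y}\big)\le(C+\log(1/\delta))/y .
$$
Choose $\delta$ small and then $y$ large. \fin

\subsection{A recursion with finite range}

Let $k_0=\lceil\sqrt\Lambda\rceil$ and $e_l=1+l(r-1)/k_0$. Let $W_1,\dots,W_{k_0}$ be independent complex white noises on $\mathbb R$ with intensity $\dd u/2\pi$. Define
$$
\mathsf k_l(u)=1_{\{|u|\le\Lambda\}}\int_{e_{l-1}}^{e_l}\sqrt{\theta/s}\,e^{isu}\dd s,\qquad \Xi_l=\mathsf k_l*W_l,
$$
$$
\mathsf T_r(u)=\prod_{l=1}^{k_0}(I+\Xi_l(u)\mathsf C).
$$
We take jointly measurable versions. The law of $\mathsf T_r$ depends only on $\theta,r,R$. It is invariant under $\mathsf T_r\mapsto\lambda\mathsf T_r\lambda^{-1}$ for $\lambda\in\T$, because this multiplies every $W_l$ by $\lambda^2$.

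\begin{lem}\label{couple}
Let $3/2\le r\le L$, $b\ge\Lambda^2$ and $T=T_{b,rb}$. One can couple $T$ with a field $\widetilde T$ on $\T$, the pair being independent of $\mathcal F_b$, so that the following hold.

(a) $E\|T(z)-\widetilde T(z)\|^2\le C\Lambda^{-1/2}$. Each moment of $\|T(z)\|$ and of $\|\widetilde T(z)\|$ is uniformly bounded.

(b) The restrictions of $\widetilde T$ to two sets at distance greater than $2\Lambda/b$ are independent. For each $z$, the field $(\widetilde T(ze^{ix}))_{|x|\le1}$ has the law of $(\mathsf T_r(bx))_{|x|\le1}$.

(c) For each $z$ and $p$ there is a standard complex Gaussian variable $\mathcal N$ with $E|T(z)p-e^{\sqrt{\theta\log r}\,\mathcal N}p|^2\le C|p|^2/b$.
\end{lem}
\pf Let $(A_l,B_l)$ be independent pairs of random real-linear maps with mean $I$, and suppose $\sum_lE(\|A_l-I\|^2+\|B_l-I\|^2)\le C$. Then
\begin{equation}\label{prod}
E\Big\|\prod_lA_l-\prod_lB_l\Big\|^2\le C\sum_lE\|A_l-B_l\|^2 .
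\end{equation}
Indeed, $d_l=(A_l\cdots A_1-B_l\cdots B_1)p$ is a martingale with increments $(A_l-I)d_{l-1}+(A_l-B_l)B_{l-1}\cdots B_1p$, and Gronwall's lemma applies.

Construct $\Xi_l$ as above, with white noises on $\mathbb R/2\pi b\mathbb Z$, and put $\widetilde T(e^{iu/b})=\prod_l(I+\Xi_l(u)\mathsf C)$. This gives (b). For integers $k\in I_l=(be_{l-1},be_l]$, realize $\zeta_k$ as $b^{-1/2}\int e^{-iku/b}W_l(\dd u)$. Then
$$
\sum_{k\in I_l}\sqrt{\theta/k}\,\zeta_ke^{iku/b}=(\mathsf k^b_l*W_l)(u),\qquad \mathsf k_l^b(u)=\frac1b\sum_{k\in I_l}\sqrt{\theta b/k}\,e^{iku/b}.
$$
For $|u|\le\Lambda$, this Riemann sum satisfies $|\mathsf k^b_l-\mathsf k_l|\le C\Lambda/b$. For $|u|\le\pi b$, summation by parts gives $|\mathsf k_l^b(u)|\le C/|u|$. Hence $E|\mathsf k_l^b*W_l-\Xi_l|^2\le C/\Lambda$.

Let $A_l=T_{be_{l-1},be_l}(z)$. The difference $A_l-I-\sum_{k\in I_l}\xi_kz^k\mathsf C$ is the martingale sum $\sum_{k\in I_l}\xi_kz^k\mathsf C(T_{be_{l-1},k-1}(z)-I)$, whose second moment is $O(k_0^{-2})$. Replacing $\xi_k$ by $\sqrt{\theta/k}\,\zeta_k$ in the linear term adds $O(b^{-2})$. So $E\|A_l-I-\Xi_l\mathsf C\|^2\le C/\Lambda$, and (\ref{prod}) gives the first part of (a). The moment bounds follow from (\ref{mom}), and from the fact that $\widetilde T(z)p$ has the law of $p\prod_l(1+\Xi_l(0))$ with $\sum_lE|\Xi_l(0)|^2\le\theta\log r$.

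For (c), write $T(z)p=p\prod_k(1+\omega_k\xi_k)$ with predictable $\omega_k\in\T$. The variables $\omega_k\zeta_k$ are again independent standard complex Gaussians. Choose $a=1+O(1/b)$ with $a^2\sum_{b<k\le rb}1/k=\log r$. Apply (\ref{prod}) to $1+\omega_k\xi_k$ and $\exp(a\sqrt{\theta/k}\,\omega_k\zeta_k)$, whose difference has second moment $O(b^{-2})$. \fin

\subsection{The barrier}

From now on $R$ is large and $R^4\le\ell\le R^5$, so that $R\le j_0\le R^{5/4}$. Define
$$
b_j=2^j\ \ (0\le j\le j_0),\qquad b_j=n2^{j-\ell-1}\ \ (j_0<j\le\ell),\qquad b_{\ell+1}=rn/2 .
$$
Put $r_j=b_{j+1}/b_j$. For $j<\ell$ this equals $2$, except that $r_{j_0}\in[2,4)$. Set
$$
j_1=\ell-R,\quad b_*=b_{j_1},\quad \Pi_j=b_j^{-\sqrt\theta}P_{b_j},\quad Y_j=-\alpha\log|\Pi_j| .
$$
Define $\tau>0$ by $\tau^\alpha=\frac14(\log n)^{3/2}$. Then $P_{n/2}=nw_n\tau\Pi_\ell$ and $D_m(\dd z)=m(Y_{j_0})_+e^{-Y_{j_0}}\dd z$.

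Let $Q_z$ be the probability measure with density proportional to $|\Pi_\ell(z)|^\alpha$. By (\ref{mom}), for $j\le\ell$ and $\mathcal F_{b_j}$-measurable $B\ge0$,
\begin{equation}\label{tilt}
cE_{Q_z}B\le b_jE[e^{-Y_j(z)}B]\le CE_{Q_z}B .
\end{equation}

\begin{lem}\label{ballot}
Write $Y_j=Y_j(z)$. For $H\ge h$ and $1\le j\le\ell$,
$$
Q_z\big(\min_{l\le j}Y_l\ge-H,\ Y_j\le H\big)\le CH^3j^{-3/2}.
$$
If $j<\ell$, then
$$
Q_z\big(\min_{l\le\ell}Y_l\ge-H,\ Y_j\vee Y_\ell\le H\big)\le CH^6j^{-3/2}(\ell-j)^{-3/2}.
$$
Also $E_{Q_z}Y_{j_0}^2\le Cj_0$ and $Q_z(Y_{j_0}>R/2)+Q_z(Y_{j_1}-Y_\ell>R/4)\le\varepsilon_R$.
\end{lem}
\pf Under $Q_z$ the process has independent increments, where $Y_0$ is counted as a step from $0$. By (\ref{mom}),
$$
E_{Q_z}e^{s(Y_{j+1}-Y_j)}=r_j^{s^2}(1+O(2^{-j}))
$$
for complex $|s|\le1/2$. So the increments have uniformly bounded exponential moments. By Cauchy's formula their means are $O(2^{-j})$ and their variances are $2\log r_j+O(2^{-j})$. These facts and Chernoff's inequality give the last assertions.

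Take $k$ consecutive increments and centre them, possibly reversing their order and signs. Let $S_l$ be their partial sums, and let $l_0$ be the first $l$ with $S_l<-3H$. Optional stopping gives
$$
E_{Q_z}[(S_k)_+;l_0>k]\le E_{Q_z}(S_{l_0\wedge k})_-\le3H+C\log(k+1)\le CH .
$$
By Harris' inequality, the left side is at least $Q_z(l_0>k)E_{Q_z}(S_k)_+\ge c\sqrt k\,Q_z(l_0>k)$; compare~\cite{DSW}. Hence $Q_z(l_0>k)\le CH/\sqrt k$.

Now suppose that a stretch of $k$ steps of $Y$ starts and ends in $[-H,H]$ and stays above $-H$. Its first third and its reversed last third each satisfy an event of the kind just estimated. Given these two parts, the sum over the middle third lies in a prescribed interval of length $4H$. This has probability at most $CH/\sqrt k$ by the Berry--Esseen theorem. The product is at most $CH^3k^{-3/2}$. Use this bound once for the first assertion and twice for the second. \fin

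\begin{lem}\label{good}
Let $\Omega_0$ be the event that $Y_j\ge-h$ on $\T$ for all $j\le\ell$ and that $\tau\|\Pi_\ell\|_\infty\le R^{1/(10\gamma)}$. Then $\mathbb P(\Omega_0^c)\le CR^{-c}$.
\end{lem}
\pf By Bernstein's inequality, $Y_j\le\min_\T Y_j+C$ on an arc of length $1/b_j$. So $\max_\T e^{-Y_j}$ is at most a constant times the martingale $\int|\Pi_j|^\alpha/E|\Pi_j(1)|^\alpha$. By Doob's inequality, the first condition fails with probability at most $Ce^{-h}$.

Suppose that only the second condition fails. Define $y$ by $e^y=\tau^\alpha R^{-\alpha/(10\gamma)}$, so that $y+C\le h$. The set of $z$ with $\min_jY_j(z)\ge-h$ and $Y_\ell(z)\le y+C$ then has measure at least $c/b_\ell$. By Markov's inequality, (\ref{tilt}) and Lemma~\ref{ballot}, this has probability at most $Ce^yh^3\ell^{-3/2}\le Ch^3R^{-\alpha/(10\gamma)}$. \fin

\subsection{The decomposition into arcs}

Choose arcs $J\subset\T\setminus\{1\}$ of length $1/(\Lambda b_*)$, with centres $z_J=e^{ix_J}$, $0<x_J<2\pi$. We require that their mutual distances be at least $1/(\Lambda^2b_*)$ and that they cover all of $\T$ except a set of measure $O(1/\Lambda)$. If $\sigma\ne0$ we also require $\sigma e^{i(\rho-1)nx_J}=1$. This is possible, because consecutive solutions are at most $2\pi L/n$ apart, while $1/(\Lambda^2b_*)=2^{R+1}/(\Lambda^2n)$.

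On $J$ we use the coordinate $u=n(x-x_J)$, so that $|u|\le2^R/\Lambda$ and $n\,\dd z=\dd u/2\pi$. Put $t(z)=t_J=|\varphi(z_J)|\vee\Lambda^{-1}$ on $J$, and $t=|\varphi|\vee\Lambda^{-1}$ off the arcs. In case (A), write $\varphi(z_J)z_J^n=\lambda_J|\varphi(z_J)|$ with $\lambda_J\in\T$, and set
$$
\tilde g=\lambda_J(e^{iu}+|\sigma|e^{i\rho u})\ \text{ on }J,\qquad \tilde g=g/t\ \text{ off the arcs}.
$$
Then $\|\tilde g\|_\infty\le2$ and $\|g-t\tilde g\|_\infty\le C/\Lambda$. In case (B) we have $t=\varphi$, and $\sigma z^n=e^{iu}$ on $J$.

Let $\mathcal I_{j_0}=\mathcal I_{j_1}=[R^{1/6},R]$, and let $\mathcal I_j=[h,\infty)$ for $j_0<j<j_1$. Put
$$
\mathcal K_j(p)=p\,1\{-\alpha\log|p|\in\mathcal I_j\},\qquad S_j=r_j^{-\sqrt\theta}T_{b_j,b_{j+1}} .
$$
Define functions $f_j$, vanishing off the arcs, by the following rules for $z\in J$:
\begin{equation}\label{chain}
\begin{aligned}
f_{j_0}(z)&=\mathcal K_{j_0}(\tau t_J\Pi_{j_0}(z_J)),\\
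f_{j+1}(z)&=\mathcal K_{j+1}(S_j(z_J)f_j(z)),&&j_0\le j<j_1,\\
f_{j+1}(z)&=S_j(z)f_j(z),&&j_1\le j<\ell .
\end{aligned}
\end{equation}
Up to time $j_1$, the function $f_j$ equals the constant $\tau t_J\Pi_j(z_J)$ on $J$ until some $\mathcal K_j$ sends it to zero. In that event we say that $J$ is killed.

Let $A=9/(\gamma-\alpha)$ and $F(p)=\varpi(|p|)p$. Here $\varpi=1$ on $[R^{-A},R^A]$, $\varpi=0$ outside $[R^{-A}/2,2R^A]$, and $\varpi$ is interpolated linearly in between. The Lipschitz constant of $F$ is bounded. Finally, put
\begin{equation}\label{XJ}
X_J=n\int_JG\big(z,T_{b_\ell,b_{\ell+1}}(z),F(f_\ell(z))\big)\dd z,
\end{equation}
where $G(z,T,p)=\re\big(\overline{\tilde g(z)}(Tp-p)\big)$ in case (A), and $G(z,T,p)=i|(I+\sigma z^n\mathsf C)Tp|^\gamma$ in case (B).

\begin{lem}\label{reduce}
$E|e^{iX}-\prod_Je^{iX_J}|\le CR^{-c}$.
\end{lem}
\pf Put $f=\tau t\Pi_\ell$. We first show that
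\begin{equation}\label{approx}
E\Big[1_{\Omega_0}\,n\int_\T|f-F(f_\ell)|^\gamma\Big]\le CR^{-1/3}.
\end{equation}
We have $nE|f(z)|^\alpha\le C\ell^{3/2}\le CR^8$. On $\Omega_0$ we have $|f|\le R^A$ and $|f|^\gamma\le CR^{1/10}|f|^\alpha$. So the complement of the arcs contributes $\varepsilon_R$. Also $|f-F(f)|^\gamma\le R^{-9}|f|^\alpha$ on $\Omega_0$, which contributes $O(1/R)$. It remains to compare $F(f)$ with $F(f_\ell)$ on the arcs.

By rotation invariance and (\ref{bern}), for $z\in J$ and $j\le j_1$,
\begin{equation}\label{osc}
E|\Pi_j(z)-\Pi_j(z_J)|^\alpha\le C\Lambda^{-\alpha}E|\Pi_j(z)|^\alpha .
\end{equation}
If $J$ is not killed, then on $J$
$$
f-f_\ell=\tau t_JS_{\ell-1}\cdots S_{j_1}\big(\Pi_{j_1}-\Pi_{j_1}(z_J)\big).
$$
Since $|F(p)-F(p')|^\gamma\le R^C|p-p'|^\alpha$, these arcs contribute $\varepsilon_R$ by (\ref{mom}) and (\ref{osc}).

Next, $F(f(z))\ne0$ implies $Y_\ell(z)\le h$. By (\ref{tilt}), the killed arcs contribute at most
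$$
CR^{1/10}\ell^{3/2}\sup_J\sup_{z\in J}Q_z\big(\min_jY_j(z)\ge-h,\ Y_\ell(z)\le h,\ J\text{ is killed}\big).
$$
By (\ref{osc}), $Q_z(|\Pi_j(z)-\Pi_j(z_J)|>\frac12|\Pi_j(z)|)\le C\Lambda^{-\alpha}$. So, except with probability $\varepsilon_R$, we have $|Y_j(z)-Y_j(z_J)|\le C$ for all $j\le j_1$. Moreover $|\log(\tau t_J)|\le C(\log R)^2$. Killing then forces one of the following:
\begin{itemize}
\item $Y_j(z)\le2h$ for some $j_0<j<j_1$;
\item $Y_j(z)\le2R^{1/6}$ for $j=j_0$ or $j=j_1$;
\item $Y_j(z)>R/2$ for $j=j_0$ or $j=j_1$.
\end{itemize}
By Lemma~\ref{ballot}, the probability above is at most
$$
Ch^6\sum_{j=j_0}^{j_1}j^{-3/2}(\ell-j)^{-3/2}+CR\cdot R^{-3/2}\ell^{-3/2}+\varepsilon_R\le Ch^6R^{-1/2}\ell^{-3/2}.
$$
This proves (\ref{approx}).

Now condition on $\mathcal F_{n/2}$, which contains $\Omega_0$, and write $T=T_{b_\ell,b_{\ell+1}}$. In case (A),
$$
X-\sum_JX_J=n\re\langle(T-I)\tau\Pi_\ell,g-t\tilde g\rangle+n\re\langle(T-I)(f-F(f_\ell)),\tilde g\rangle .
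$$
By Lemma~\ref{var}(a), the conditional second moment is at most
$$
C\Lambda^{-2}n\|\tau\Pi_\ell\|_2^2+Cn\|f-F(f_\ell)\|_2^2 .
$$
Its expectation on $\Omega_0$ is at most $\varepsilon_R+CR^{-1/3}$.

In case (B), the quantity $[f]=(n\int|f|^\gamma)^{1/(\gamma\vee1)}$ satisfies the triangle inequality, and $x\mapsto\exp(-x^{\gamma\vee1})$ is Lipschitz on $[0,\infty)$. By (\ref{mom}) and Jensen's inequality,
$$
E_{n/2}\Big|e^{iX}-\prod_Je^{iX_J}\Big|\le C\,[f-F(f_\ell)] .
$$
In both cases (\ref{approx}) and Lemma~\ref{good} finish the proof. \fin

\section{The cross terms and the leading term}\label{leading}

Fix an arc $J$. Its \emph{reference chain} is given by (\ref{chain}) and (\ref{XJ}) with the following independent inputs. For $j_0\le j<j_1$, replace $S_j(z_J)$ by multiplication by
$$
\Gamma_j=r_j^{-\sqrt\theta}\exp\big(\sqrt{\theta\log r_j}\,\mathcal N_j\big),
$$
with $\mathcal N_j$ standard complex Gaussian. For $j_1\le j\le\ell$, replace $T_{b_j,b_{j+1}}(z_Je^{ix})$ by a copy of $\mathsf T_{r_j}(b_jx)$.

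Let $q_{j,J}(f)$ be the expectation of $e^{iX_J}$ for the reference chain started from $f$ at time $j$. For $j<j_1$ its argument is a constant, and
\begin{equation}\label{heat}
q_{j,J}(p)=E\,q_{j+1,J}(\mathcal K_{j+1}(\Gamma_jp)).
\end{equation}
In the variable $\log p$, this is the planar heat flow with drift and absorption, evaluated at the remaining variance $\theta\log(b_*/b_j)$. Note that $|q_{j,J}|\le1$ and $q_{j,J}(0)=1$. We run these functions along the true chain:
$$
U_j=\prod_Jq_{j,J}(f_j)\quad(j_0\le j\le\ell),\qquad U_{\ell+1}=\prod_Je^{iX_J}.
$$
Put $M_{j,J}=b_j\int_J|f_j|^\alpha$. By (\ref{mom}),
\begin{equation}\label{mass}
E\sum_JM_{j,J}\le C\tau^\alpha\le R^C .
\end{equation}
Let $\nu=(\alpha\wedge1)/2$ and $\Delta(p,p')=|p-p'|^\nu(|p|^{\alpha-\nu}+|p'|^{\alpha-\nu})$.

\begin{lem}\label{reg}
For $j_0\le j\le\ell$,
$$
|q_{j,J}(f)-q_{j,J}(f')|\le R^Cb_j\int_J\Delta(f,f'),\qquad|1-q_{j,J}(f)|\le R^Cb_j\int_J|f|^\alpha .
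$$
\end{lem}
\pf The second bound is the first with $f'=0$. The function $F$ is Lipschitz, is bounded by $2R^A$, and vanishes for $|p|\le R^{-A}/2$. Since $\nu\le\gamma\wedge1$, it follows in both cases that
\begin{equation}\label{Greg}
\begin{split}
&|G(z,T,F(p))-G(z,T',F(p'))|\\
&\qquad\le R^C(1+\|T\|+\|T'\|)^C\big(\Delta(p,p')+\|T-T'\|^\nu|p|^\alpha\big).
\end{split}
\end{equation}
This proves the lemma for $j=\ell$.

Let $S=2^{-\sqrt\theta}\mathsf T_2(u)$. By Lemma~\ref{couple}(a) and (\ref{mom}), $E|Sp|^\alpha\le\frac12(1+\varepsilon_R)|p|^\alpha$. Linearity and H\"older's inequality give
$$
E\Delta(Sp,Sp')\le\tfrac12(1+\varepsilon_R)\Delta(p,p').
$$
Since $(1+\varepsilon_R)^R\le2$, backward induction proves the lemma for $j\ge j_1$.

For $j<j_1$ we have $E|\Gamma_j|^\alpha=1/r_j$. By (\ref{heat}), the second bound passes from $j+1$ to $j$ with no change in the constant. Differentiating the Gaussian kernel in (\ref{heat}) then gives $|\nabla q_{j,J}(p)|\le R^Cb_j|J||p|^{\alpha-1}$. This proves the first bound when $|p-p'|\le\frac12(|p|\vee|p'|)$. Otherwise the first bound follows from the second. \fin

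\begin{lem}\label{cross}
For $j_0\le j\le\ell$, we have $E|E_{b_j}[U_{j+1}]-U_j|\le\varepsilon_R$. Consequently $E|E_m[U_{\ell+1}]-U_{j_0}|\le\varepsilon_R$.
\end{lem}
\pf Write $U_{j+1}=\prod_JA_J$ for its defining factorization. Let $\widetilde A_J$ be obtained from $A_J$ on replacing $T_{b_j,b_{j+1}}$ by the field $\widetilde T$ of Lemma~\ref{couple}.

\medskip\noindent Step 1). The backward equation cancels the terms that involve a single arc. More precisely,
\begin{equation}\label{diag}
E_{b_j}|A_J-\widetilde A_J|+\big|E_{b_j}\widetilde A_J-q_{j,J}(f_j)\big|\le\varepsilon_RM_{j,J}.
\end{equation}
For $j\ge j_1$, the second term is zero by Lemma~\ref{couple}(b). The first is bounded by Lemma~\ref{couple}(a), together with Lemma~\ref{reg} if $j<\ell$ and with (\ref{Greg}) if $j=\ell$.

Let $j<j_1$, and let $p$ be the value of $f_j$ on $J$. We may assume $p\ne0$. Write $q=q_{j+1,J}$ and $\mathcal K=\mathcal K_{j+1}$. By Lemma~\ref{couple}(a) and (c), there is a copy $\Gamma$ of $\Gamma_j$ such that each of $A_J,\widetilde A_J$ has the form $q(\mathcal K(\Gamma'p))$ with $E_{b_j}|\Gamma-\Gamma'|^2\le C\Lambda^{-1/2}$. Let $B$ be the event that exactly one of $\Gamma p,\Gamma'p$ is sent to zero by $\mathcal K$. Then
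$$
|q(\mathcal K(\Gamma'p))-q(\mathcal K(\Gamma p))|\le|q(\Gamma'p)-q(\Gamma p)|+|1-q(\Gamma p)|1_B .
$$
On $B$, either $|\Gamma-\Gamma'|>\Lambda^{-1/8}$, or $|\Gamma|$ is within $\Lambda^{-1/8}$ of one of two given numbers. As $|\Gamma|$ has a bounded density, $B$ has conditional probability at most $C\Lambda^{-1/8}$. By Lemma~\ref{reg} and the Cauchy--Schwarz inequality, the right side has conditional mean at most $\varepsilon_RM_{j,J}$. Now (\ref{heat}) gives (\ref{diag}).

\medskip\noindent Step 2). We isolate the cross terms, as in the Chen--Stein method~\cite{AGG}. Write $J\sim J'$ if $J\ne J'$ and their distance is at most $2\Lambda/b_j$. Order the arcs. All factors have modulus at most $1$, so telescoping gives
$$
\Big|E_{b_j}\prod_J\widetilde A_J-\prod_JE_{b_j}\widetilde A_J\Big|\le\sum_J\Big|E_{b_j}\Big[(\widetilde A_J-E_{b_j}\widetilde A_J)\prod_{J'<J}\widetilde A_{J'}\Big]\Big| .
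$$
If the factors with $J'\sim J$ are replaced by $1$, the expectation vanishes by Lemma~\ref{couple}(b). This replacement changes the product by at most $\sum_{J'\sim J}|1-\widetilde A_{J'}|$. Lemma~\ref{reg}, or (\ref{Greg}) if $j=\ell$, and Minkowski's inequality give $E_{b_j}|1-\widetilde A_J|^2\le R^CM_{j,J}^2$. Together with (\ref{diag}), we obtain
\begin{equation}\label{ito}
\big|E_{b_j}[U_{j+1}]-U_j\big|\le\varepsilon_R\sum_JM_{j,J}+R^C\sum_{J\sim J'}M_{j,J}M_{j,J'} .
\end{equation}

\noindent Step 3). If $b_j>2\Lambda^3b_*$, the last sum is empty. Otherwise each arc has at most $C(1+\Lambda^2b_*/b_j)$ neighbours, and the sum is at most
$$
C(1+\Lambda^2b_*/b_j)\sum_JM_{j,J}^2 .
$$
For $j\le j_1$, the barrier gives $M_{j,J}\le e^{-h}b_j/b_*$. For $j>j_1$ with $b_j\le2\Lambda^3b_*$, Minkowski's inequality and (\ref{mom}) give
$$
E_{b_*}M_{j,J}^2\le\Lambda^CM_{j_1,J}^2\le\Lambda^Ce^{-h}M_{j_1,J}.
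$$
By (\ref{mass}), in all cases the expectation of (\ref{ito}) is at most $\varepsilon_R+R^C\Lambda^Ce^{-h}$. There are at most $R^5$ steps, so the second claim follows. \fin

It remains to evaluate $U_{j_0}$. Let $\Psi(y)$ be the average of $1-q_{j_1,J}(p)$ over the constants $p$ with $|p|^\alpha=e^{-y}$. In the coordinate $u$, the reference chain after time $j_1$ lives on $|u|\le2^R/\Lambda$. It uses the fields $\mathsf T_2(2^{-R-1}u),\dots,\mathsf T_2(u/4)$ and $\mathsf T_r(u/2)$.

In case (B), it follows that $q_{j_1,J}(p)\in[0,1]$ depends on neither $n$ nor $J$. In case (A), $q_{j_1,J}(p)=E\exp(i\re(\bar\lambda_JZ(p)))$, where the law of the complex integral $Z(p)$ depends on neither $n$ nor $J$. For $\lambda\in\T$, the variable $Z(\lambda p)$ has the law of $\lambda Z(p)$, by the invariance of $\mathsf T_r$ and because $F(\lambda p)=\lambda F(p)$. Hence
$$
\Psi(y)=E\int_\T\big(1-\cos\re(\lambda Z(e^{-y/\alpha}))\big)\dd\lambda .
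$$
In both cases $\Psi$ is therefore nonnegative and depends only on $R$ and $\mathbf a$. Define
$$
\kappa_R(\mathbf a)=\frac{\sqrt\pi}{4}\,\Lambda\int_{R^{1/6}}^Rye^y\Psi(y)\,\dd y .
$$
The kernels $\mathsf k_l$ depend continuously on $r$ in $L^2$, so $\kappa_R$ is continuous by dominated convergence. Since $b_*|J|=1/(2\pi\Lambda)$, Lemma~\ref{reg} gives $\kappa_R\le R^C$.

\begin{lem}\label{lead}
$$
E\Big|U_{j_0}-\exp\Big(-\kappa_R\int|\varphi|^\alpha\dd D_m\Big)\Big|\le CR^{-c}\big(1+\kappa_R\|\varphi\|_\infty^\alpha\big).
$$
\end{lem}
\pf Let $J$ be an arc on which $f_{j_0}=p\ne0$, and put $y=-\alpha\log|p|\in[R^{1/6},R]$. Set
$$
v=2\log(b_*/m)=2\log n+O(R^{5/4}).
$$
Without killing, $-\alpha\log|p\,\Gamma_{j_0}\cdots\Gamma_{j-1}|$ is a Brownian motion with unit drift started from $y$. It is observed up to time $v$, at gaps $2\log r_j<3$.

The argument of $\Gamma_{j_0}\cdots\Gamma_{j_1-1}$ is independent of these moduli and is Gaussian with variance $\theta v/4$. Its density modulo $2\pi$ is uniform up to a relative error $\varepsilon_R$. By (\ref{heat}) and Lemma~\ref{reg}, we get $|1-q_{j_0,J}(p)-\psi_J|\le\varepsilon_RM_{j_0,J}$, where
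$$
\psi_J=\int_{R^{1/6}}^R\Psi(y')\,\mathsf p(y,y')\,\frac{e^{-(y'-y-v)^2/2v}}{\sqrt{2\pi v}}\,\dd y' .
$$
Here $\mathsf p(y,y')$ is the probability that a Brownian bridge from $y$ to $y'$, of duration $v$, is at least $h$ at the observation times. Put $\psi_J=0$ on the other arcs. We have $0\le\psi_J\le R^CM_{j_0,J}\le R^Ce^{-h}$. So $|q_{j_0,J}(f_{j_0})-e^{-\psi_J}|\le\varepsilon_RM_{j_0,J}$, and by (\ref{mass})
\begin{equation}\label{expo}
E\big|U_{j_0}-e^{-\sum_J\psi_J}\big|\le\varepsilon_R .
\end{equation}

The reflection principle, applied to the whole bridge and to each gap, gives
$$
1-e^{-2(y-h)(y'-h)/v}\le\mathsf p(y,y')\le1-e^{-2yy'/v}+\ell e^{-2h^2/3}.
$$
Since $y,y'\in[R^{1/6},R]$ and $cR^4\le v\le CR^5$, we obtain $\mathsf p(y,y')=(1+O(R^{-1/7}))\,2yy'/v$. Also
$$
e^{-(y'-y-v)^2/2v}=(1+O(R^{-2}))\,e^{y'-y}\,m/b_* .
$$
Write $Y=Y_{j_0}$. We have $e^{-y}=\frac14(\log n)^{3/2}t_J^\alpha e^{-Y(z_J)}$, $y=(1+O(R^{-1/7}))Y(z_J)$ and $1/b_*=2\pi\Lambda|J|$. The powers of $\log n$ cancel, and
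\begin{equation}\label{sumpsi}
\sum_J\psi_J=(1+O(R^{-1/7}))\,\kappa_R\widetilde D,\qquad\widetilde D=\sum_{J:\,f_{j_0}\ne0\text{ on }J}t_J^\alpha|J|\,mY(z_J)e^{-Y(z_J)} .
\end{equation}

We compare $\widetilde D$ with $\int|\varphi|^\alpha\dd D_m$. By (\ref{tilt}) and Lemma~\ref{ballot}, $E[mY_+e^{-Y}]\le R^C$ at each point. So replacing $t_J^\alpha$ by $|\varphi|^\alpha$ on $J$ costs $\varepsilon_R$ in $L^1$, and so does removing the complement of the arcs from $D_m$.

On $\Omega_0$, Bernstein's inequality gives $|\Pi_{j_0}(z)-\Pi_{j_0}(z_J)|\le me^{h/\alpha}/b_*\le n^{-1/2}$ for $z\in J$. The function $p\mapsto|p|^\alpha\log_+(1/|p|)$ is $\nu$-H\"older. So replacing $Y(z)$ by $Y(z_J)$ in $D_m$ costs at most $Cmn^{-\nu/2}\le\varepsilon_R$.

Finally, an arc omitted from $\widetilde D$ has $Y(z_J)\le2R^{1/6}$ or $Y(z_J)>R/2$. By (\ref{tilt}) and Lemma~\ref{ballot}, the expected contribution of these arcs on $\Omega_0$ is at most $C\|\varphi\|_\infty^\alpha R^{2/3}j_0^{-3/2}+\varepsilon_R$. Therefore
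$$
E\Big[1_{\Omega_0}\Big|\widetilde D-\int|\varphi|^\alpha\dd D_m\Big|\Big]\le CR^{-5/6}\|\varphi\|_\infty^\alpha+\varepsilon_R .
$$
Combine this with (\ref{expo}), (\ref{sumpsi}), Lemma~\ref{good} and $\kappa_R\le R^C$. The relative error in (\ref{sumpsi}) costs $O(R^{-1/7})$, since $|e^{-(1+\delta)x}-e^{-x}|\le C|\delta|$ for $x\ge0$ and $|\delta|\le1/2$. \fin

Lemmas~\ref{reduce}, \ref{cross} and~\ref{lead} prove Proposition~\ref{key}, and with it Theorems~\ref{main} and~\ref{freeze}.

\end{document}
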